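# Quadratic dNLS and mKdV at the critical regularity, and periodic cubic NLS below L²

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the integrable quadratic derivative NLS and the real mKdV equations are globally well-posed in the scaling-critical space $H^{-1/2}(\mathbb R)$, for data of any size. We also prove global well-posedness in $H^s(\mathbb R)$, $-\frac12<s<0$, for a general class of flows with $N\times N$ Lax pairs. On the circle, we prove that the Wick-ordered cubic NLS is globally well-posed in $H^s$ for $-\frac14\le s<0$. Modulo constant phases, this holds in the sharp range $s>-\frac12$. The proofs rest on a Phragmén–Lindelöf bound for the transfer matrix in time. They use neither commuting flows nor local smoothing.

## 1. Results

Following [KV, HKV], we call an equation *globally well-posed in $H^s$* if its solution map extends from $\mathbb R\times H^\infty$ to a jointly continuous map $\mathbb R\times H^s\to H^s$. Such an extension is unique and is a group. Smooth solutions with convergent data then converge in $H^s$, locally uniformly in time.

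### The line

Consider
$$iq_t+\tfrac1{\sqrt3}q_{xx}+2i\bar q\bar q_x=0,\tag{qdNLS}$$
$$u_t=-u_{xxx}\pm6u^2u_x,\qquad u\text{ real}.\tag{mKdV}$$
Both are scaling-critical at $s=-\frac12$.

Grünrock [G] proved global well-posedness of (qdNLS) in $L^2$. Klaus [K] proved a priori bounds for $-\frac12<s<0$ and asked whether well-posedness holds at negative regularity. Harrop-Griffiths, Killip and Vişan [HKV] proved global well-posedness of cubic NLS and of real and complex mKdV for $s>-\frac12$. For NLS and complex mKdV, the endpoint fails by norm inflation at the origin.

**Theorem 1.** *Equation (qdNLS) is globally well-posed in $H^s(\mathbb R)$ for $-\frac12\le s<0$. Equation (mKdV), with either sign, is globally well-posed in $H^{-1/2}(\mathbb R)$. All orbits are bounded.*

The appendix of [HKV] shows a weaker form of endpoint ill-posedness for focusing real mKdV, namely growth of norms from bounded data. This is compatible with Theorem 1, which gives uniform bounds on compact sets of data.

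Theorem 1 is a case of a general result. Let $J$ be a normal $N\times N$ matrix, with distinct eigenvalues $\omega_a$ and spectral projections $P_a$ of any rank. Write $X^\parallel=\sum_aP_aXP_a$ and $X^\perp=X-X^\parallel$. Let $E$ be a real vector space of matrices with $X^\parallel=0$, which are either all Hermitian or all skew-Hermitian.

A *Lax flow* is a one-parameter group on $H^\infty(\mathbb R;E)$ with two properties. First, its orbits $U$, called smooth solutions, lie in $C^\infty(\mathbb R;H^\infty)$. Second, there are an integer $d\ge1$ and scalar polynomials $\Omega_a$ such that each orbit admits a smooth matrix $V(t,x,k)$, polynomial of degree at most $d$ in $k$, with
$$U_t-V_x+[kJ+U,V]=0,\qquad \lim_{|x|\to\infty}V=\Omega(k):=\sum_a\Omega_a(k)P_a.\tag{1}$$
Let $\Lambda$ be the cyclic shift, $(\Lambda\psi)_j=\psi_{j+1}$ for $j\in\mathbb Z/N\mathbb Z$.

**Theorem 2.** *(a) Every Lax flow is globally well-posed in $H^s(\mathbb R)$ for $-\frac12<s<0$, with bounded orbits.*

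*(b) If $J=\Lambda$ and $E$ consists of traceless diagonal matrices, the same holds for $s=-\frac12$.*

Part (a) covers the vector and matrix NLS equations, which were also asked about in [K]. It covers the NLS hierarchy flow of order $2j$, for which Adams [A] obtained global well-posedness when $s\ge(j-1)/2$.

### The circle

On $\mathbb T=\mathbb R/\mathbb Z$ consider
$$iq_t=-q_{xx}\pm2|q|^2q,\tag{NLS}$$
$$ip_t=-p_{xx}\pm2\Big(|p|^2-2\int_{\mathbb T}|p|^2\Big)p.\tag{WNLS}$$
Smooth solutions are related by $p=e^{4i\mu t}q$, where $\mu=\pm\int|q|^2$.

Both equations are globally well-posed in $L^2$ [B]. Below $L^2$, (NLS) is ill-posed because this phase diverges; see [GO]. For (WNLS), the known results include:

- existence, without uniqueness, for $s>-\frac18$ [GO];
- a priori bounds for $s>-\frac12$ [KVZ];
- well-posedness in Fourier–Lebesgue spaces [GH, OW1];
- almost sure results for random data [CO, D].

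To my knowledge, well-posedness was not known in $H^s(\mathbb T)$ for any $s<0$.

**Theorem 3.** *Take either sign.*

*(a) Equation (WNLS) is globally well-posed in $H^s(\mathbb T)$ for $-\frac14\le s<0$.*

*(b) For $-\frac12<s<0$, the flow of (NLS) extends to a jointly continuous flow on $H^s(\mathbb T)/U(1)$, with the metric $\inf_\theta\|f-e^{i\theta}g\|_{H^s}$.*

The range in (b) is sharp, by norm inflation at the origin for $s\le-\frac12$ [OW2]. Thus a constant phase is the only obstruction to well-posedness in the whole subcritical range.

I do not determine whether Wick ordering removes this obstruction when $s<-\frac14$. I also make no claim of uniqueness among all distributional solutions, or of ill-posedness below the range of Theorem 1.

### Method

For a smooth solution, define the transfer matrix in time by
$$\partial_tT=VT,\qquad T(0,x,k)=I.$$
It is entire in $k$, and $\log\|T^{\pm1}\|\le C(1+|k|^d)$ with $C$ depending on high norms of the solution. On rays away from the spectrum, however, $T$ can be expressed through Jost solutions, which only involve the rough norm. The Phragmén–Lindelöf principle spreads this rough bound to the whole plane.

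Consequently $T$ survives in the rough limit, even when $V$ has no meaning there. Two limits with the same data have transfer matrices whose quotient is constant, by Liouville's theorem. This forces the limits to agree.

The last step is in the spirit of Borg–Marchenko uniqueness. S. Zhang [Z] uses such a quotient to prove uniqueness of regular solutions of the NLS hierarchy, taking the growth bound from the time equation. The new ingredients here are the uniform bound at low regularity, the endpoint analysis, and the control of the Floquet phase on the circle. Jost solutions are normalized as in [BC]. Conserved norms are built by integrating in the spectral parameter, as in [KT, KVZ, K].

## 2. Preliminaries

For an integer $L\ge3$, $R\ge1$ and $|k_0|=1$, let
$$\Gamma=\{k:(k/k_0)^L\in[R^L,\infty)\}.$$
This is a union of $L$ half-lines.

**Lemma 4.** *Let $f$ be an entire matrix function with $\log\|f\|\le C_f(1+|k|^{L/3})$. Let $0\le\gamma\le L/3$ and $C_0\ge0$.*

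*(i) If $\log\|f\|\le C_0|k|^\gamma$ on $\Gamma$, then $\log\|f\|\le C_{R,L}\,C_0(1+|k|^\gamma)$ on $\mathbb C$. This bound does not depend on $C_f$.*

*(ii) If $\|f\|\lesssim|k|^{1/2}$ on $\Gamma$, then $f$ is constant.*

*Proof.* Put $w=R^L-(k/k_0)^L$. Let $h_0=1$, and let $h_b=\operatorname{Re}w^{b/L}$ (principal branch) for $0<b<L/2$. Then $h_b$ is continuous on $\mathbb C$, harmonic off $\Gamma$, and
$$\cos(\pi b/L)|w|^{b/L}\le h_b\le|w|^{b/L}.$$
On $\Gamma$ we have $|k|^\gamma\le R^\gamma+2h_\gamma$. For $\varepsilon>0$, the function
$$\log\|f\|-C_0(R^\gamma+2h_\gamma)-\varepsilon h_{2L/5}$$
is subharmonic off $\Gamma$, nonpositive on $\Gamma$, and tends to $-\infty$ at infinity. It is therefore nonpositive everywhere. Letting $\varepsilon\to0$ gives (i).

For (ii), apply (i) with $\gamma=0$ to $(f(k)-f(0))/k$. This function is bounded, hence constant, and it tends to zero along $\Gamma$. ∎

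**Lemma 5.** *Let $G$ be entire with $\log\|G\|\le C(1+|k|^\gamma)$, where $0<\gamma<1$. If $\{\lambda\in\mathbb R:\|G(i\lambda)\|>4\}$ has density zero, then $G$ is constant.*

*Proof.* Let $\eta>0$. For $C_1$ large, $u=\log^+(\|G\|/C_1)$ vanishes near $0$, and the set $Z=\{\lambda:u(i\lambda)>0\}$ satisfies $|Z\cap[-\rho,\rho]|\le\eta\rho$ for all $\rho>0$. In particular $S=\sup u(k)/|k|^\gamma$ is finite.

Since $\gamma<1$, the subharmonic function $u$ is bounded by its Poisson integral in each of the right and left half-planes. The average of the Poisson kernel over $|z|\le2\rho$ is $O(\rho/(\rho^2+\lambda^2))$. For $|k|=\rho$, the sub-mean inequality and a dyadic decomposition give
$$u(k)\lesssim\rho^{-2}\int_{|z|\le2\rho}u\lesssim S\int_Z\frac{|\lambda|^\gamma\rho}{\rho^2+\lambda^2}\,d\lambda\lesssim_\gamma\eta S\rho^\gamma.$$
For small $\eta$ this forces $S=0$, so $G$ is bounded. ∎

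We use the following standard estimates. They hold for $-\frac12<\tau\le0$, uniformly over intervals $I$, on $\mathbb R$ and uniformly on circles of length at least one:
$$\begin{gathered}\|fg\|_{H^\tau}\lesssim\|f\|_{H^\tau}(\|g\|_\infty+\|g'\|_{H^\tau}),\\ \|1_If\|_{H^\tau}\lesssim\|f\|_{H^\tau},\qquad \Big|\int_Ifg\Big|\lesssim\|f\|_{H^\tau}\|g\|_{H^{\tau+1}}.\end{gathered}\tag{2}$$
For the first, split $g$ into a low-frequency part in $W^{1,\infty}$ and a high-frequency part in $H^{\tau+1}$. Also, $H^{\tau+1}$ is an algebra embedded in $L^\infty$.

For $\kappa\ge1$ put $f_\kappa(x)=\kappa^{-1}f(x/\kappa)$ and $\|f\|_{s,\kappa}^2=\int(\xi^2+\kappa^2)^s|\hat f|^2\,d\xi$. Direct calculation gives
$$\|f_\kappa\|_{H^s}=\kappa^{-\frac12-s}\|f\|_{s,\kappa},\qquad\int_K^\infty\kappa^{2s}\|f_\kappa\|^2_{H^\sigma}\,d\kappa\approx\|f\|_{s,K}^2\quad(\sigma<s<0).\tag{3}$$
The same holds on $\mathbb T$, with sums over $\xi$ and with $f_\kappa$ defined on $\mathbb R/\kappa\mathbb Z$.

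For $-\frac12\le s<0$, we have $\|f_\kappa\|_{H^s}\le\|f\|_{H^s}$ and $\|f_\kappa\|_{H^s}\to0$ as $\kappa\to\infty$. At the endpoint, the limit follows from dominated convergence.

## 3. The line

In case (a) of Theorem 2, fix $\sigma=\tau\in(-\frac12,s)$ and set
$$W=0,\qquad\mathcal L=kJ+U.$$
In case (b), set $s=-\frac12$, $\sigma=-1$, $\tau=0$, and
$$W=(\partial+1)^{-1}U,\qquad\mathcal L=ke^{-W}Je^W+W.$$
In both cases $e^{-W}(\partial-kJ-U)e^W=\partial-\mathcal L$ for smooth $U$.

In case (b) we use the critical Sobolev inequality [Oz]:
$$\|w\|_{L^p}^p\le(C\sqrt p)^p\|w\|_{L^2}^2\|w\|_{H^{1/2}}^{p-2},\qquad2\le p<\infty.\tag{4}$$

If $U_n\rightharpoonup U$ in $H^s$, then for each $k$,
$$\mathcal L_n\to\mathcal L\quad\text{in }H^\tau_{\rm loc}.\tag{5}$$
In case (a) this is Rellich's theorem. In case (b), $W_n\to W$ in $L^p_{\rm loc}$ for all finite $p$, and (4) bounds $e^{C|W_n|}$ in $L^1_{\rm loc}$ for every $C$.

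Take $L=3d$ and $R=1$. Choose $k_0$ so that $\operatorname{Re}k(\omega_a-\omega_b)\ne0$ on $\Gamma$ whenever $a\ne b$. Then, for $k\in\Gamma$,
$$\text{every bounded solution of }C'=k[J,C]\text{ is constant, with }C^\perp=0.\tag{6}$$

### Jost matrices

**Lemma 6.** *There is $\delta_0>0$ with the following property. For $U\in H^s(\mathbb R;E+iE)$ with $\|U\|_{H^s}<\delta_0$, and $k\in\Gamma$ with $\kappa=|k|$, there is an invertible matrix function $M(x,k;U)$ such that:*

1. *$M'=\mathcal LM-kMJ$, $M(-\infty)=I$, and $M(+\infty)^\perp=0$.*
2. *For fixed $k$, the map $U\mapsto M\in C([-\infty,\infty])$ is holomorphic, and $M^{\pm1}$ are bounded in $H^{\tau+1}_{\rm loc}$ uniformly in $U$.*
3. *$\|M^{\pm1}\|_\infty\lesssim\kappa^{1/8}$, and $\|M-I\|_\infty\le\frac1{10}$ when $\kappa=1$. In case (a), $\|M-I\|_\infty\lesssim\kappa^{-1/2-s}$.*
4. *$\|M(+\infty)-I\|\lesssim\|U_\kappa\|_{H^\sigma}^2$.*

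*Proof.* Put $z=k/\kappa$. For a matrix potential $B$, let $|||B|||=\|B\|_{H^\tau}+\|B^\parallel\|_{L^1}$. We solve $\Psi'=z[J,\Psi]+B\Psi$ in the form
$$\Psi=I+\int_{-\infty}^x\big(B^\parallel\Psi^\parallel+B^\perp\Psi^\perp\big)^\parallel+(\partial-z\operatorname{ad}J)^{-1}(B\Psi)^\perp.$$
We work in the space of $\Psi\in C([-\infty,\infty])$ with finite norm
$$\|\Psi\|_\infty+\|\Psi'\|_{H^\tau}+\|\Psi^\perp\|_{H^{\tau+1}}.$$
By the choice of $k_0$, the resolvent maps $H^\tau$ to $H^{\tau+1}$ on the $\perp$ components. By (2), the linear operator on the right has norm $O(|||B|||)$. For small $B$, the Neumann series gives a solution that is holomorphic in $B$ and within $O(|||B|||)$ of $I$. Moreover,
$$\|\Psi(+\infty)-I\|\lesssim\|B^\parallel\|_{L^1}+|||B|||^2.$$

In case (a), take $B=U_\kappa$ and $M(x)=\Psi(\kappa x)$. All claims follow from (3).

In case (b), take $w=(\partial+1)^{-1}U_\kappa$ and
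$$B=w+z(e^{-w}Je^w-J)=w+z[J,w]+z\sum_{l\ge2}\frac{(-\operatorname{ad}w)^lJ}{l!}.$$
The two linear terms have no $\parallel$ part, and $\|w\|_{H^{1/2}}<\delta_0$. Since $\sum(C\sqrt l)^l/l!<\infty$, inequality (4) shows that $B$ is holomorphic in $U$, with
$$\|B\|_{L^2}\lesssim\|w\|_{L^2}=\|U_\kappa\|_{H^{-1}},\qquad\|B^\parallel\|_{L^1}\lesssim\|U_\kappa\|_{H^{-1}}^2.$$
Set $M(x)=e^{D(x)}\Psi(\kappa x)$, where
$$D=w(\kappa\,\cdot)-W=(1-\kappa)(\partial+\kappa)^{-1}(\partial+1)^{-1}U\in H^{3/2}.$$
The matrices $w$ and $W$ are diagonal, and $D'=W-\kappa w(\kappa\,\cdot)$. This gives the differential equation in claim 1. Cauchy–Schwarz in frequency gives $\|D\|_\infty\lesssim\delta_0\sqrt{\log2\kappa}$. Also $D(\pm\infty)=0$, and $D=0$ when $\kappa=1$. The remaining claims follow. ∎

**Lemma 7.** *Let $U$ be a smooth solution with $\|U(t)\|_{H^s}<\delta_0$ on a time interval containing $0$. On that interval, for $k\in\Gamma$, the matrix $M(+\infty)$ is conserved and*
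$$\mathcal T(t):=e^{-W(t)}T(t)e^{W(0)}=M(t)e^{t\Omega}M(0)^{-1}.\tag{7}$$

*Proof.* The matrix $\hat M=e^WM$ solves $\hat M'=k[J,\hat M]+U\hat M$. By (1), so does
$$Z=\hat M_t-V\hat M+\hat M\Omega.$$
By Lemma 6, $Z$ is bounded in $x$ and vanishes at $-\infty$. Applying (6) to $\hat M^{-1}Z$ gives $Z=0$, which proves (7). At $+\infty$ we obtain $\partial_tM(+\infty)=[\Omega,M(+\infty)]=0$. ∎

### A convex conserved quantity

Put $c_a=\operatorname{Re}(k_0\omega_a)$ and
$$\alpha(\kappa,U)=\sum_ac_a\operatorname{tr}P_a\big(M(+\infty,\kappa k_0;U)-I\big).$$
Expand the equation for $\hat M$ in powers of a smooth $U$. The quadratic term of $M(+\infty)$ is
$$\int\big(U(\partial-k\operatorname{ad}J)^{-1}U\big)^\parallel\,dx.$$
Write $U_{ba}=P_bUP_a$. For $U^*=\pm U$, the quadratic term of $\alpha$ is therefore
$$\alpha_2=\pm\sum_{a\ne b}c_a\int\frac{\|\hat U_{ba}(\xi)\|_{HS}^2}{i\xi+\kappa k_0(\omega_a-\omega_b)}\,d\xi.$$
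This extends to $H^s$ by density. Symmetrizing under $(a,b,\xi)\mapsto(b,a,-\xi)$ gives
$$\pm\operatorname{Re}\alpha_2=\frac12\sum_{a\ne b}\int\frac{\kappa(c_a-c_b)^2\|\hat U_{ba}\|_{HS}^2}{|i\xi+\kappa k_0(\omega_a-\omega_b)|^2}\,d\xi\approx\|U_\kappa\|_{H^{-1}}^2.$$

By Lemma 6 and (3), $\int_1^\infty\kappa^{2s}\alpha\,d\kappa$ is bounded and holomorphic on the complex ball of radius $\delta_0$. It has no constant or linear term. For $E$-valued $U$ define
$$\mathcal E(U)=\pm\operatorname{Re}\int_1^\infty\kappa^{2s}\alpha(\kappa,U)\,d\kappa.$$
By (3), its Hessian at zero is comparable to $\|\cdot\|_{H^s}^2$. Cauchy's estimates bound its third derivative. Hence there are $0<\delta<\delta_0$ and $c>0$ such that, on the closed ball of radius $\delta$,
$$\mathcal E(U)\approx\|U\|_{H^s}^2,\qquad\mathcal E(\tilde U)\ge\mathcal E(U)+d\mathcal E(U)(\tilde U-U)+c\|\tilde U-U\|_{H^s}^2.\tag{8}$$
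Thus $\mathcal E$ is weakly lower semicontinuous on this ball. Moreover, weak convergence together with convergence of $\mathcal E$ implies strong convergence.

Choose $\varepsilon>0$ so that
$$\mathcal O=\{U:\|U\|_{H^s}\le\delta,\ \mathcal E(U)<\varepsilon\}$$
lies in the ball of radius $\delta/2$. This is an open neighborhood of zero that depends only on $J,E,d,s$. By Lemma 7 and continuity in time, smooth solutions starting in $\mathcal O$ remain in $\mathcal O$ and conserve $\mathcal E$.

### Weak continuity

**Proposition 8.** *Let $U_n,\tilde U_n$ be smooth solutions in $\mathcal O$ whose initial data have the same weak limit. Let $t_n,\tilde t_n\to t$. Then $U_n(t_n)-\tilde U_n(\tilde t_n)\rightharpoonup0$ in $H^s$.*

*Proof.* Passing to a subsequence, assume $U_n(t_n)\rightharpoonup U_*$ and $\tilde U_n(\tilde t_n)\rightharpoonup\tilde U_*$. We must show that $U_*=\tilde U_*$.

*Step 1: the initial time.* Fix $k\in\Gamma$ and put $C_n=\tilde M_n(0)^{-1}M_n(0)$. With everything evaluated at time zero,
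$$C_n'=k[J,C_n]+\tilde M_n^{-1}(\mathcal L_n-\tilde{\mathcal L}_n)M_n.$$
The last term tends to zero in distributions, by (2), (5) and Lemma 6. The $C_n$ are uniformly bounded and precompact for locally uniform convergence. By (6), every limit $C$ is constant with $C^\perp=0$. In particular, $C$ commutes with $J$ and $\Omega$.

*Step 2: the entire function.* Fix $x$. The function $G_n=\tilde{\mathcal T}_n(\tilde t_n)\mathcal T_n(t_n)^{-1}$ is entire in $k$ and satisfies the growth hypothesis of Lemma 4, with a constant depending on $n$. On $\Gamma$, (7) gives
$$G_n=\tilde M_n(\tilde t_n)\,e^{\tilde t_n\Omega}C_ne^{-t_n\Omega}\,M_n(t_n)^{-1}.$$
Thus $\log\|G_n\|\le C_0|k|^d$ on $\Gamma$, uniformly in $n$. By Lemma 4(i), $(G_n)$ is a normal family, and its limits satisfy the same growth hypothesis.

By Step 1, for each fixed $k\in\Gamma$,
$$G_n=\tilde M_n(\tilde t_n)C_nM_n(t_n)^{-1}+o(1).\tag{9}$$
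Every limit of $G_n$ is therefore $O(|k|^{1/2})$ on $\Gamma$. By Lemma 4(ii), it is independent of $k$.

*Step 3: identifying the potentials.* Pass to a subsequence along which $M_n(t_n)$, $\tilde M_n(\tilde t_n)$ and $C_n$ converge locally uniformly in $x$, for each $k\in\{k_0,2k_0,\dots\}$. Let $H(x)$ be the limit of (9). By Step 2, it is the same for all these $k$.

The function $H_n=\tilde M_n(\tilde t_n)CM_n(t_n)^{-1}$ also converges to $H$. It solves $H_n'=\tilde{\mathcal L}_nH_n-H_n\mathcal L_n$. By (2) and (5), for all these $k$,
$$H'=\tilde{\mathcal L}_*H-H\mathcal L_*.\tag{10}$$

In case (a), letting $|k|\to\infty$ in Lemma 6 gives $H=I$. Then (10) says $U_*=\tilde U_*$.

In case (b), taking $k=k_0$ gives $\|H-I\|<1$, so the diagonal entries of $H$ do not vanish. Comparing powers of $k$ in (10) gives
$$H'=\tilde W_*H-HW_*,\qquad[\Lambda,e^{\tilde W_*}He^{-W_*}]=0.$$
Put $Z=\tilde W_*-W_*+\int_0^x(\tilde W_*-W_*)$, so that $Z'=\tilde U_*-U_*$. By the first equation, the diagonal entries of $e^{\tilde W_*}He^{-W_*}$ are $H_{jj}(0)e^{Z_{jj}}$. By the second, they are all equal almost everywhere.

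Hence $Z_{jj}-Z_{ll}$ takes values in a single coset of $2\pi i\mathbb Z$. It belongs to $H^{1/2}_{\rm loc}\subset VMO_{\rm loc}$, and integer-valued VMO functions on an interval are constant [BN]. So all diagonal entries of $Z'$ agree. Since $Z'$ is diagonal and traceless, $Z'=0$. ∎

### Proof of Theorem 2

Let $U_0\in\mathcal O$. Take smooth solutions in $\mathcal O$ with $U_n(0)\rightharpoonup U_0$, and times $t_n\to t$. Apply Proposition 8 to pairs of subsequences. It shows that $U_n(t_n)$ has a weak limit $\Phi_tU_0$, which depends only on $t$ and $U_0$.

Choosing strongly convergent data and using lower semicontinuity gives $\mathcal E(\Phi_tU_0)\le\mathcal E(U_0)$. So $\Phi_tU_0\in\mathcal O$. Now use $U_n(t)\rightharpoonup\Phi_tU_0$ as initial data. This gives $\Phi_{-t}\Phi_tU_0=U_0$, and hence the reverse inequality. Therefore
$$\mathcal E(\Phi_tU_0)=\mathcal E(U_0).$$

If $U_n(0)\to U_0$ strongly and $t_n\to t$, it follows that $\mathcal E(U_n(t_n))\to\mathcal E(\Phi_tU_0)$. By (8), $U_n(t_n)\to\Phi_tU_0$ strongly. Since smooth data are dense, $\Phi$ is a jointly continuous extension of the flow to $\mathbb R\times\mathcal O$.

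Finally, $U\mapsto U_\kappa$ conjugates a Lax flow to a Lax flow with the same $J,E,d$: replace $V$ by $V(t,x/\kappa,\kappa k)$. Every $U_0\in H^s$ satisfies $(U_0)_\kappa\in\mathcal O$ for large $\kappa$, including when $s=-\frac12$. So the flow extends continuously near every datum, for all times, with bounded orbits. The extensions agree on overlaps by density. ∎

### Proof of Theorem 1, and other examples

For (qdNLS), let $N=3$, $J=\Lambda$, $\zeta=e^{2\pi i/3}$, and
$$v_j=2\operatorname{Re}(\zeta^jq),\qquad b_j=2\operatorname{Re}\big(\zeta^j(\bar q^2-\tfrac i{\sqrt3}q_x)\big)=v_j^2-2|q|^2+\tfrac13(v_{j+2}-v_{j+1})_x.$$
The matrix $U=\operatorname{diag}(v_j)$ is real and traceless. Also $U^\parallel=0$, because each eigenvector of $\Lambda$ has entries of equal modulus. Set
$$V=-k^2\Lambda^2-k\operatorname{diag}(v_j+v_{j+1})\Lambda-\operatorname{diag}(b_j).$$
In (1), the coefficients of $k^3$ and $k^2$ vanish identically. The coefficient of $k$ vanishes because
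$$b_{j+1}-b_j=(v_j+v_{j+1})_x+v_{j+1}^2-v_j^2.$$
The constant term reads $\partial_tv_j+\partial_xb_j=0$, which is (qdNLS). Global $H^\infty$ solutions exist by [G] and persistence of regularity; see also [K]. So Theorem 2 applies.

Next suppose $J^2=I$ and $JU=-UJ$. Consider
$$V_2=i\big(2k^2J+2kU+J(U_x-U^2)\big),$$
$$V_3=-4k^3J-4k^2U-2kJ(U_x-U^2)-U_{xx}+2U^3-[U,U_x].$$
With these choices, (1) becomes, respectively,
$$U_t=iJ(U_{xx}-2U^3),\qquad U_t=-U_{xxx}+3(U^2U_x+U_xU^2).$$

Take $N=2$, $J=\Lambda$ and $U=cu\operatorname{diag}(1,-1)$ with $c\in\{1,i\}$. The second equation is then (mKdV), whose smooth solutions are global [KPV]. Theorem 2(b) completes the proof of Theorem 1. ∎

With $J=\operatorname{diag}(I,-I)$ and $U=\begin{pmatrix}0&q\\\pm q^*&0\end{pmatrix}$, the first equation is the matrix NLS $iq_t=-q_{xx}\pm2qq^*q$, for rectangular $q$ of any size. Its smooth solutions are global by conservation of mass and energy, so Theorem 2(a) applies. It applies likewise to the even-order NLS hierarchy flows, whose smooth solutions are global by [A].

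## 4. The circle

Fix $-\frac12<\sigma<s<0$. Write $r=\pm\bar q$, $J=\operatorname{diag}(1,-1)$, $U=\begin{pmatrix}0&q\\r&0\end{pmatrix}$ and $V=V_2$. The transfer matrix inherits from $V$ the properties
$$\det T=1,\qquad\overline{T(-\bar k)}=\Sigma T(k)\Sigma^{-1},\qquad\Sigma=\begin{pmatrix}0&1\\\pm1&0\end{pmatrix}.\tag{11}$$
Let $Y(x,k)$ be the transfer matrix of $\psi'=(kJ+U)\psi$ from $x$ to $x+1$. By the zero-curvature equation, $T$ carries solutions of this system at time $0$ to solutions at time $t$. Since $T$ is periodic in $x$,
$$Y(t)T=TY(0).\tag{12}$$

We consider a family of smooth solutions of (NLS) whose initial data are precompact in $H^s$. Estimates are uniform over this family, over $x$, and over $t$ in a bounded interval.

### Floquet solutions

Let $|\arg k|\le\pi/3$, $\kappa=|k|\ge1$, and
$$\epsilon_\kappa=\|q_\kappa\|_{H^\sigma}\le\kappa^{-1/2-s}\|q\|_{s,\kappa}.$$
When $\epsilon_\kappa$ is small, we solve the Riccati equations
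$$m'+2km=r-qm^2,\qquad n'-2kn=q-rn^2\tag{13}$$
by contraction, after rescaling to $H^{\sigma+1}(\mathbb R/\kappa\mathbb Z)$. By (2), the solutions have norm $O(\epsilon_\kappa)$ there. They are continuous in $q\in H^\sigma$, and holomorphic on a disc of radius comparable to $\kappa$ around $k$. By (2) and Cauchy's estimate,
$$\begin{gathered}\|m\|_\infty+\|n\|_\infty+\kappa\|m_k\|_\infty\lesssim\epsilon_\kappa,\\ \Big|\int_Iqm^l\Big|\lesssim\epsilon_\kappa^{l+1}\quad(l=1,2),\qquad\Big|\int_{\mathbb T}\frac{qm^2n}{1-mn}\Big|\lesssim\epsilon_\kappa^4,\end{gathered}\tag{14}$$
for intervals $I\subset\mathbb T$. Also,
$$A(k):=\int_{\mathbb T}qm=\pm\sum_{\xi\in2\pi\mathbb Z}\frac{|\hat q(\xi)|^2}{2k-i\xi}+O(\epsilon_\kappa^4).\tag{15}$$

In this section, let $M=M(q)=\begin{pmatrix}1&n\\m&1\end{pmatrix}$. Its columns are eigenvectors of $Y$, with eigenvalues $e^{k+A}$ and $e^{-k-A}$ of different moduli. By (12), $A$ is conserved as long as $\epsilon_\kappa$ stays small, and
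$$T=M(t)\operatorname{diag}\Big(e^F,\ e^{-F}\frac{\det M(0)}{\det M(t)}\Big)M(0)^{-1}.\tag{16}$$
The first components of the $t$- and $x$-equations give
$$F=\int_0^t(V_{11}+V_{12}m)\,dt',\qquad F_x=(qm)(t)-(qm)(0).\tag{17}$$

By (3) and (15), $\pm\int_K^\infty\kappa^{2s}\operatorname{Re}A(\kappa)\,d\kappa\approx\|q\|_{s,K}^2$ whenever $K^{-1/2-s}\|q\|_{s,K}$ is small. A continuity argument now recovers the bound of [KVZ]: for some large $R$,
$$\|q(t)\|_{s,K}\lesssim\|q(0)\|_{s,K}\qquad(K\ge R,\ t\in\mathbb R).\tag{18}$$
The right side tends to zero uniformly as $K\to\infty$. So the union of the orbits is precompact in $H^s(\mathbb T)$. Moreover, (14)–(17) hold at all times on
$$\mathcal C=\{|k|\ge R,\ |\arg k|\le\pi/3\},$$
with $\epsilon_\kappa\lesssim\kappa^{-1/2-s}$.

Unlike the exponent in (7), $F$ is not explicit. Its integrand is not even defined for $q\in H^s$. The next lemma controls it through its derivative in $k$.

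**Lemma 9.** *On $\mathcal C$,*
$$F=it(2k^2+4kA-2\mu)+\mathcal R(t,k)+O(\kappa^{-1-2s}),$$
*where $\mathcal R$ is independent of $x$ and $|\mathcal R(t,k)-\mathcal R(t,R)|\lesssim\kappa^{-2s}$. If $s\ge-\frac14$, then $\mathcal R(t,K)$ is uniformly bounded for real $K\ge R$, and tends to zero uniformly as $K\to\infty$.*

*Proof.* By (14) and (17), $F$ differs from its spatial mean $\langle F\rangle$ by $O(\kappa^{-1-2s})$. We have
$$V_{11}+V_{12}m=i\big(2k^2-qr+(2kq+q_x)m\big).$$
Integrating by parts and using (13),
$$\langle F\rangle=it(2k^2+4kA-2\mu)+\mathcal R,\qquad\mathcal R=i\int_0^t\!\!\int_{\mathbb T}q^2m^2.\tag{19}$$
In particular, $\mathcal R\to0$ as $k\to\infty$ for each individual smooth solution.

For $\Psi=TM(0)$ we have $\partial_t(\Psi^{-1}\Psi_k)=\Psi^{-1}V_k\Psi$, and $V_k=i(4kJ+2U)$. By (16), the $(1,1)$ entry of this identity is
$$\partial_t\Big(F_k-\frac{nm_k}{1-mn}\Big)=i\,\frac{4k(1+mn)+2qm-2rn}{1-mn}.\tag{20}$$
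Equations (13) give
$$\Big(\frac{nm_k}{1-mn}\Big)'=qm_k-\frac{2mn}{1-mn},\qquad\Big(\frac1{1-mn}\Big)'=\frac{qm+rn}{1-mn}.$$
So the spatial mean of the right side of (20) is
$$4i\Big(k+kA_k+A+\int_{\mathbb T}\frac{qm^2n}{1-mn}\Big).$$
Comparing with (19), we obtain the exact identity
$$\partial_k\mathcal R=4i\int_0^t\!\!\int_{\mathbb T}\frac{qm^2n}{1-mn}+\Big[\int_{\mathbb T}\frac{nm_k}{1-mn}\Big]_0^t.\tag{21}$$
By (14), this is $O(\kappa^{-1-2s})$. Integrating from $R$ to $k$ within $\mathcal C$ proves the first claim.

If $s\ge-\frac14$, then $\epsilon_\kappa^4\lesssim\kappa^{2s}\epsilon_\kappa^2$. Integrate (21) from $K$ to $\infty$, and use (3) and (18). This gives
$$|\mathcal R(t,K)|\lesssim\|q(0)\|_{s,K}^2+K^{-1-2s},$$
which proves the second claim. ∎

**Lemma 10.** *As $\rho\to\infty$, $|\{\lambda\in[-\rho,\rho]:\|T(t,x,i\lambda)\|>2\}|=o(\rho)$, uniformly.*

*Proof.* By (11),
$$T(i\lambda)=\begin{pmatrix}\alpha&\beta\\\pm\bar\beta&\bar\alpha\end{pmatrix},\qquad|\alpha|^2\mp|\beta|^2=1.$$
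In the focusing case this matrix is unitary, and there is nothing to prove. In the defocusing case, $\|T\|=|\alpha|+|\beta|\le1+2|\beta|$.

At any fixed time, $f=1_{[x,x+1]}q$ is bounded in $H^s(\mathbb R)$ by (2) and (18). Put $\nu(\lambda)=\|e^{-2i\lambda y}f(y)\|_{H^\sigma(\mathbb R)}$. Since $2\sigma>-1$, for $\rho\ge1$ we have
$$\int_{-\rho}^\rho\nu^2\,d\lambda\lesssim\rho\int(\rho+|\xi|)^{2\sigma}|\hat f|^2\,d\xi\lesssim\rho^{1+2\sigma-2s}=o(\rho).$$
On $[x,x+1]$, the substitution $\psi=e^{i\lambda yJ}Z$ turns the spatial system into $Z'=BZ$, with $\|B\|_{H^\sigma}\lesssim\nu$. Iterate this equation in the norm $\|Z\|_\infty+\|Z'\|_{H^\sigma}$, using (2). For small $\nu$, this gives $\|Y(x,i\lambda)-e^{i\lambda J}\|\lesssim\nu$.

Fix a small $\eta>0$. Outside a subset of $[-\rho,\rho]$ of measure $O(\eta\rho)+o(\rho)$, we have $|\sin\lambda|\ge4\eta$, and $\|Y-e^{i\lambda J}\|\le\eta$ at both times $0$ and $t$. For these $\lambda$, (12) gives
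$$8\eta|\beta|\le\|[e^{i\lambda J},T]\|\le2\eta(1+2|\beta|).$$
Hence $|\beta|\le\frac12$ and $\|T\|\le2$. Since $\eta$ is arbitrary, the lemma follows. ∎

### Proof of Theorem 3

Let $q_j,\tilde q_j$ be smooth solutions whose data converge in $H^s$ to the same limit. Let $t_j,\tilde t_j\to t$. Define
$$\theta_j=\begin{cases}2\mu_jt_j,&s\ge-\frac14,\\2\mu_jt_j-\operatorname{Im}\mathcal R_j(t_j,R),&s<-\frac14,\end{cases}\qquad p_j=e^{2i\theta_j}q_j(t_j),$$
and define $\tilde p_j$ in the same way. When $s\ge-\frac14$, these are the values of the corresponding solutions of (WNLS).

By precompactness, we may pass to a subsequence with $p_j\to p$ and $\tilde p_j\to\tilde p$ in $H^s$. We will show that
$$\tilde p=g^2p\ \text{ for a constant }|g|=1,\qquad\text{with }g=1\text{ if }s\ge-\tfrac14.\tag{22}$$
This makes the subsequential limit unique: in $H^s$ for part (a), and in the quotient for part (b). Precompactness and density of smooth data then give both continuous extensions.

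Fix $x$ and put $T_j=e^{i\theta_jJ}T(t_j,x,k;q_j)$. This matrix still satisfies (11) and Lemma 10. Note that $M(e^{2i\theta}q)=e^{i\theta J}M(q)e^{-i\theta J}$. So (16) and Lemma 9 give, on $\mathcal C$,
$$T_j=M(p_j)\operatorname{diag}(e^{\phi_j},e^{-\phi_j}\Delta_j)M(q_j(0))^{-1},\tag{23}$$
where $\Delta_j=\det M(q_j(0))/\det M(p_j)$ and
$$\phi_j=it_j(2k^2+4kA_j)+f_j,\qquad f_j=c_j+O(\kappa^{-2s}),\qquad c_j=\operatorname{Re}\mathcal R_j(t_j,R).$$

We use Lemma 4 with $L=6$ and $k_0=1$. Then $\Gamma\subset\mathcal C\cup(-\overline{\mathcal C})$, and by (11) norm bounds on $\mathcal C$ hold on all of $\Gamma$.

*Step 1: $c_j$ is bounded.* By (23), $\log\|T_j\|=|c_j|+O(\kappa^2)$ on $\mathcal C$. By Lemma 4(i), $e^{-|c_j|}T_j$ is a normal family. Its limits do not vanish at $k=R$.

Suppose $|c_j|\to\infty$ along a convergent subsequence. The limit then vanishes at every $i\lambda$ for which $\|T_j(i\lambda)\|\le2$ infinitely often. By Lemma 10, these $\lambda$ form a set of positive measure. This is impossible for a nonzero entire function. So $c_j$ is bounded, and likewise $\tilde c_j$.

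*Step 2: the quotient is constant.* The matrices $G_j=\tilde T_jT_j^{-1}$ now satisfy $\log\|G_j\|\lesssim1+|k|^2$ on $\mathbb C$. Pass to a subsequence along which $G_j\to G$ locally uniformly in $k$, for every rational $x$.

For fixed $k\in\mathcal C$, the diagonal factors in (23) and their inverses are bounded. Moreover, $M(\tilde q_j(0))^{-1}M(q_j(0))\to I$ and $\tilde A_j-A_j\to0$. Therefore
$$G=M(\tilde p)\operatorname{diag}\Big(g,\ g^{-1}\frac{\det M(p)}{\det M(\tilde p)}\Big)M(p)^{-1},\qquad g(x,k)=\lim_je^{\tilde f_j-f_j}.\tag{24}$$
The limit defining $g$ exists because $G$ determines every subsequential limit.

It follows that $\log\|G\|\lesssim|k|^{-2s}$ on $\Gamma$. By Lemma 4(i), $\log\|G\|\lesssim1+|k|^{-2s}$ on $\mathbb C$. By Lemma 10 and Fatou's lemma, $\|G(i\lambda)\|\le4$ outside a set of density zero. Here we used $\|T_j^{-1}\|=\|T_j\|$. Since $-2s<1$, Lemma 5 shows that $G$ is independent of $k$.

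*Step 3: identifying the constant.* By (24),
$$G\binom1{m(p)}=g\binom1{m(\tilde p)}.$$
Letting $k\to+\infty$ and using (14) gives $G_{21}=0$. By (11), $G$ is then diagonal and unitary. Thus $g=G_{11}$ is independent of $k$, has modulus one, and $m(\tilde p)=g^{-2}m(p)$.

By Lemma 9, $f_j(x,k)-f_j(0,k)=O(\kappa^{-1-2s})$, and the same holds for $\tilde f_j$. Letting $k\to+\infty$ shows that $g$ is independent of $x$. If $s\ge-\frac14$, then $f_j$ and $\tilde f_j$ tend to zero uniformly as $k\to+\infty$, so $g=1$.

By continuity, $m(\tilde p)=g^{-2}m(p)$ for all $x$. Finally, (13) and (14) show that $2km(p)\to\pm\bar p$ in distributions as $k\to+\infty$, and likewise for $\tilde p$. Hence $\tilde p=g^2p$. This proves (22) and Theorem 3. ∎
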